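\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\M}{{\mathcal M}}
\newcommand{\E}{{\mathcal E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rough magnetic potentials of critical size]
{Endpoint Strichartz estimates for Schr\"odinger operators with a rough
magnetic potential of critical size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $H=(i\nabla+A)^2+V$ in $\R^n$, $n\ge3$, with large potentials
taken from scale-invariant classes that impose no regularity. The full
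family of Strichartz estimates, including the retarded double endpoint,
holds modulo finitely many bound states if and only if every zero-energy
state satisfies $|x|\psi\in L^2$. This is automatic when $n\ge7$. We also
show that every nontrivial Strichartz estimate can fail for a compactly
supported $A\in L^n$, and that the endpoint can fail when
$|A|\le |x|^{-1}(\log|x|)^{-1/2}$.
\end{abstract}

\maketitle

\section{Background}

The subject of this paper is the evolution $e^{-itH}$ generated by
\[
H=(i\nabla+A)^2+V=-\Delta+L,\qquad
L=i(A\cdot\nabla+\nabla\cdot A)+W,\quad W=|A|^2+V,
\]
where $A$ is a real vector field and $V$ a real function on $\R^n$,
$n\ge3$. Call $(p,q)$ admissible if $\frac2p+\frac nq=\frac n2$ and
$2\le p\le\infty$. The endpoint pair is $(2,q_*)$, with
$q_*=\frac{2n}{n-2}$. Bound states do not disperse, so the expected
Strichartz estimates carry the projection $P_{ac}$ onto the absolutely
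continuous subspace:
\begin{align}
\|e^{-itH}P_{ac}u_0\|_{L^p_tL^q_x}&\les\|u_0\|_2,\label{eq:hom}\\
\Big\|\int_{s<t}e^{-i(t-s)H}P_{ac}F(s)\,ds\Big\|_{L^p_tL^q_x}
&\les\|F\|_{L^{\tilde p'}_tL^{\tilde q'}_x}.\label{eq:inhom}
\end{align}
For $L=0$ they hold for all admissible $(p,q)$ and $(\tilde p,\tilde q)$
\cite{KeT98}. They are unaffected by the rescaling $A\mapsto rA(rx)$,
$V\mapsto r^2V(rx)$, and they make no reference to derivatives of $A$. One
would like hypotheses with the same two features.

Erdo\u{g}an, Goldberg and Schlag \cite{EGS09} proved \eqref{eq:hom} for
$p>2$ when $A$ is continuous, decays like $|x|^{-1-\eps}$, and has half a
derivative in a weighted $L^{2n}$ space. Goldberg \cite{G11} dispensed with
the half derivative. He kept continuity and the restriction $p>2$, and
needed $\sum_{j\ge0}2^{3j}\|A\|^2_{L^\infty(|x|\sim2^j)}<\infty$, a decay
rate of about $|x|^{-3/2}$. The endpoint was reached in \cite{DFVV10} under
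a smallness condition on the field, and by D'Ancona \cite{D20} for large
potentials. The latter result assumes $H\ge0$, decay like $|x|^{-1-\eps}$,
half a derivative, and pointwise bounds on $\dv A$ and on the tangential
magnetic field. Scale-invariant hypotheses were available for small $A$
\cite{GST07}, for special homogeneous fields \cite{JZ24}, and for $A=0$
\cite{M20}. The theorems for large potentials in
\cite{EGS09,G11,D20,M20} all exclude eigenvalues and resonances at zero.

We measure the magnetic potential in the norm
\[
\|A\|_\M:=\sum_{j=1}^n\|A\|_{L^1_{x_j}L^\infty}
=\sum_{j=1}^n\int_\R\operatorname*{ess\,sup}_{\{x_j=s\}}|A|\,ds,
\]
which is invariant under translation and under the rescaling above. Our
hypotheses are:
\begin{align}
&V\text{ is a limit in $L^{n/2,\infty}$ of bounded, compactly supported
functions,}\tag{C1}\label{C1}\\
&A\text{ is a limit in $\M$ of bounded, compactly supported
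functions.}\tag{C2}\label{C2}
\end{align}
Condition \eqref{C2} holds for every measurable $A$ with
$\sum_{j\in\mathbb Z}2^j\|A\|_{L^\infty(|x|\sim2^j)}<\infty$. It holds more
generally if $|A|\le\sum c_kr_k^{-1}\1_{B(x_k,r_k)}$ with $\sum c_k<\infty$
and arbitrary centers and radii. The potentials of
\cite{EGS09,G11,D20,M20} are all included.

Since $|A(x)|^n\le\prod_j\operatorname{ess\,sup}_{\{y_j=x_j\}}|A(y)|$, we
have $\|A\|_n\le\|A\|_\M$. Thus $W$ also satisfies \eqref{C1}.
Approximating the coefficients and using Sobolev's inequality, we find for
each $\delta>0$ a ball $B_R$ and a constant $C$ such that
\begin{equation}\label{eq:garding}
|\la Lu,u\ra|\le\delta\|\nabla u\|_2^2+C\|u\|^2_{L^2(B_R)},
\qquad u\in\dot H^1.
\end{equation}
The form $Q(u,v)=\la\nabla u,\nabla v\ra+\la Lu,v\ra$ is therefore bounded
on $\dot H^1$ and closed on $H^1$, and it defines $H$. A \emph{zero-energy
state} is a function $\psi\in\dot H^1$ with $Q(\psi,\cdot)=0$. This covers
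both eigenfunctions and resonances.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and assume \eqref{C1} and \eqref{C2}. The following are
equivalent.
\begin{itemize}
\item[(i)] Every zero-energy state satisfies $|x|\psi\in L^2$.
\item[(ii)] The projection $I-P_{ac}$ has finite rank, and \eqref{eq:hom}
and \eqref{eq:inhom} hold for all admissible pairs, including
$p=\tilde p=2$.
\end{itemize}
Statement {\rm(i)} is always true if $n\ge7$ or $V\ge0$. It implies the
smoothing estimate
\begin{equation}\label{eq:kato}
\big\|g(x)|\nabla|^{1/2}e^{-itH}P_{ac}u_0\big\|_{L^2_tL^2_x}
\les\|g^2\|_\M^{1/2}\|u_0\|_2.
\end{equation}
Whether or not {\rm(i)} holds, \eqref{eq:hom} and \eqref{eq:inhom} are
valid on bounded time intervals with $P_{ac}$ removed.
\end{theorem}

The state $\psi=\la x\ra^{2-n}$, which belongs to $A=0$ and
$V=-n(n-2)\la x\ra^{-4}$, violates (i) in every dimension $n\le6$. For
$A=0$ and rapidly decaying $V$, the role of $n=7$ can already be seen in
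the range $q<n/2$ of $L^q$ bounds for wave operators; see \cite{GG16} and
its references.

It is tempting to replace \eqref{C2} by $A\in L^n$, or by a Coulomb bound
with a small constant. Both statements are false, even locally in time.

\begin{theorem}\label{thm:counter}
Let $n\ge3$ and $V=0$, and consider the estimate
\begin{equation}\label{eq:local}
\|e^{-itH}u_0\|_{L^p([0,1];L^q)}\le C\|u_0\|_2.
\end{equation}
\begin{itemize}
\item[(a)] Suppose $\theta(r)\ge1$ tends to infinity as $r\to0$, or as
$r\to\infty$. There is a potential with $|A(x)|\le\theta(|x|)/|x|$ for
which \eqref{eq:local} fails at every admissible pair except $(\infty,2)$.
It is smooth away from the origin, and it lies in $L^s$ for all
$1\le s<\infty$ and in $L^1_{x_j}L^\infty$ for $j=2,\dots,n$. In the first
case it has compact support.
\item[(b)] Suppose $\theta:[1,\infty)\to(0,1]$ is nonincreasing and
$\int_1^\infty\theta(r)^2\,\frac{dr}r=\infty$. There is a smooth potential,
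supported in $|x|\ge1$, with $|A(x)|\le\theta(|x|)/|x|$, for which
\eqref{eq:local} fails at the endpoint.
\end{itemize}
\end{theorem}

Finitely many eigenfunctions contribute a bounded amount to
\eqref{eq:local}, so statement (ii) is false for these operators. By (a),
none of the $n$ terms in $\|A\|_\M$ can be omitted. The earlier
counterexamples of Fanelli and Garcia \cite{FG11} decay more slowly than
$|x|^{-1}$ by a power.

On the power scale, decay like $|x|^{-\alpha}$ thus guarantees the full
family of estimates precisely when $\alpha>1$. A logarithmic gap remains.
If $|A|\les|x|^{-1}(\log|x|)^{-\beta}$ at infinity, all estimates hold for
$\beta>1$, the endpoint can fail for $\beta\le\frac12$, and all can fail
for $\beta<0$. We do not decide the endpoint for $\frac12<\beta\le1$, or
the other exponents for $0\le\beta\le1$.

The proof follows Kato \cite{K65} and Rodnianski and Schlag \cite{RS04} in
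reducing everything to uniform resolvent bounds. From \cite{G11} we take
the idea of splitting $A\cdot\nabla$ with powers of the time frequency,
which commute with $A$. Here the splitting is adapted pointwise to the size
of $A$, and this restores the critical scaling. The endpoint comes from a
variant of the retarded estimate of Ionescu and Kenig \cite{IK05} in the
mixed norms of \cite{KPV93}, as it does in \cite{DFVV10,D20}.

The main difficulty is at high energy, where $L$ is not small. For bounded
$A$ with short-range decay, Vodev \cite{V14} overcame it with Carleman
estimates. We argue by contradiction with a limiting measure, in the spirit
of \cite{B02}, and show that the support of that measure can have no
outermost point. The lemma behind this step also gives rapid decay of
embedded eigenfunctions, in the manner of \cite{A75,IS06}, so no unique
continuation theorem is needed. Section~\ref{sec:res} contains the
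resolvent estimates. Sections~\ref{sec:proof} and~\ref{sec:counter} contain
the proofs of the two theorems.

\section{Resolvent and Smoothing Estimates}\label{sec:res}

Write $R(z)=(H-z)^{-1}$ and $R_0(z)=(-\Delta-z)^{-1}$, with
$z=\tau+i\eps$, $\eps>0$, and $\kappa=|z|^{1/2}$. All constants are
independent of $z$. Let $Z=L^{q_*,2}$ and $Z^*=L^{q_*',2}$ be Lorentz
spaces. We use the embedding $\dot H^1\subset Z$ and the H\"older
inequality $\int|U||u|^2\les\|U\|_{n/2,\infty}\|u\|_Z^2$. In particular
$\||x|^{-1}u\|_2\les\|u\|_Z$ and $\|f\|_{Z^*}\les\||x|f\|_2$.

With $\hat F(\tau)=\int e^{it\tau}F(t)\,dt$, the damped propagator
\[
\Gamma_\eps F(t)=i\int_{s<t}e^{-\eps(t-s)}e^{-i(t-s)H}F(s)\,ds
\]
satisfies $\widehat{\Gamma_\eps F}(\tau)=R(z)\hat F(\tau)$. The function
$e^{-\eps|t|}$ is an average of characters, so a mixed-norm bound for the
undamped operator passes to $\Gamma_\eps$, uniformly in $\eps$. If the time
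exponents equal $2$, testing on products $a(t)f(x)$ then bounds $R(z)$
between the spatial spaces. Keel and Tao \cite[Theorem 10.1]{KeT98} proved
that the free undamped operator maps $L^2_tZ^*$ to $L^2_tZ$. Hence
\begin{equation}\label{eq:KT}
\|\Gamma^0_\eps F\|_{L^2_tZ}\les\|F\|_{L^2_tZ^*},\qquad
\|R_0(z)f\|_Z\les\|f\|_{Z^*},
\end{equation}
where $\Gamma^0_\eps$ is the free damped propagator.

For $u\in H^1$ and measurable $E\subset\R^n$, define
\begin{align*}
[u]_E^2&:=\|\1_Eu\|_Z^2+\sup_w\int_E
\Big(\kappa w|u|^2+\frac{w}{\kappa+w}|\nabla u|^2\Big),\\
\|u\|_X&:=[u]_{\R^n}+\sup_w\big\|w^{1/2}|\nabla|^{1/2}u\big\|_2 .
\end{align*}
The suprema are over $w\ge0$ with $\|w\|_\M\le1$. Let $\|\cdot\|_{X^*}$ be
the dual norm. All of these depend on $\kappa$. We need three elementary
properties:
\begin{gather}
\|u\|_X\les\|\nabla u\|_2+\big(\kappa\|u\|_2\|\nabla u\|_2\big)^{1/2}
\les\|(\kappa+|\nabla|)u\|_2,\label{eq:ell}\\
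\|u\|_X\les\|u\|_Z+\kappa^{1/2}\|u\|_{L^\infty_{x_j}L^2}
\quad\text{if $|\xi|\sim\kappa$ on $\supp\hat u$},\label{eq:band}\\
\int_{E\cap B_R}\Big(\frac{|u|^2}{R^2}
+\frac{|\nabla u|^2}{1+2nR\kappa}\Big)\les[u]_E^2.\label{eq:loc}
\end{gather}
The first follows from $\|w\|_n\le1$ and Sobolev's inequality. The second
follows from $\|w\|_{L^1_{x_j}L^\infty}\le1$ and Bernstein's inequality.
For the third, take $w=(2nR)^{-1}\1_{B_R}$. By \eqref{eq:ell}, a Fourier
multiplier with symbol $O((\kappa+|\xi|)^{-2})$ maps $X^*$ to $X$.

Let $L_E$ be the operator with coefficients $\1_EA$ and $\1_EW$, and put
$\gamma(E)=\|\1_EA\|_\M+\|\1_EW\|_{n/2,\infty}$. By \eqref{C1} and
\eqref{C2}, $\gamma(E)$ tends to zero as a ball $E$ shrinks to a point, and
\[
\rho(R):=\gamma(\{|x|\ge R\})\to0\quad\text{as }R\to\infty.
\]
Our factorization of the first-order term is the identity
\begin{equation}\label{eq:factor}
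w=\Big(\frac{w}{\kappa+w}\Big)^{1/2}(\kappa w+w^2)^{1/2}.
\end{equation}
Apply it to $w=\1_E|A|/\|\1_EA\|_\M$, and note that
$\int_Ew^2|u|^2\les[u]_E^2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:LE}
\|L_Eu\|_{X^*}\le C_n\,\gamma(E)\,[u]_E.
\end{equation}

A Hilbert norm is also required. Set $w_0=|A|+\la x\ra^{-2}\in\M$ and
$U=w_0^2+|V|+\la x\ra^{-2}\in L^{n/2,\infty}$, and let
\[
e(u)=(\kappa w_0+U)|u|^2+\frac{w_0}{\kappa+w_0}|\nabla u|^2,
\qquad\|u\|_e^2=\int e(u).
\]
Using \eqref{eq:factor} with $w=w_0$, we have
\begin{equation}\label{eq:e}
\int_Ee(u)\les[u]_E^2,\qquad
|\la L_Eu,v\ra|\les\Big(\int_Ee(u)\Big)^{1/2}\|v\|_e .
\end{equation}

\begin{lemma}\label{lem:free}
The following bounds hold, and they remain true with $R_0(\bar z)$ in place
of $R_0(z)$:
\begin{gather}
\|R_0(z)f\|_X\les\|f\|_{X^*},\label{eq:free1}\\
\eps^{1/2}\|R_0(z)f\|_2\les\|f\|_{X^*},\qquad
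\eps^{1/2}\|R_0(z)h\|_X\les\|h\|_2,\label{eq:free2}\\
\int_\R\|R_0(z)\hat F(\tau)\|_e^2\,d\tau\les\|F\|^2_{L^2_tZ^*}.
\label{eq:free3}
\end{gather}
\end{lemma}

\begin{proof}
The statements for $\bar z$ follow by conjugation and time reversal. Choose
finitely many $\beta\in C_c^\infty(\{\frac12<|\xi|<2\})$, each supported in
one of the half-spaces $\pm\xi_j>c$, such that
$\sum_{\beta}\sum_{N\in2^{\mathbb Z}}\beta(\xi/N)=1$. Here $c\le\frac12$
depends only on $n$. Let
$\varphi\in C_c^\infty(\{\zeta\in\mathbb C:|\zeta|<c^2/2\})$ equal $1$ near
zero, and put
\[
m=m_{N,\beta}=\beta(\xi/N)\,\varphi\big(N^{-2}(|\xi|^2-z)\big).
\]
Then $R_0(z)=R_{\rm ell}+\sum m(D)R_0(z)$, where $R_{\rm ell}$ has symbol
$O((\kappa+|\xi|)^{-2})$. For each $z$ only $O(1)$ of the symbols $m$ are
nonzero, and these have $N\sim\kappa$.

Fix one of them, say with $\xi_1>cN$ on its support, and write
$\xi=(\xi_1,\xi')$. Let $\sigma=(z-|\xi'|^2)^{1/2}$ with $\im\sigma>0$. On
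$\supp m$ the number $\sigma^2$ is within $c^2N^2/2$ of $\xi_1^2$. So
$(\xi_1+\sigma)/N$ and its reciprocal agree there with functions of
$(\tau/N^2,\xi/N)$ that are bounded in $C_c^\infty$. These multipliers, and
$m$ itself, have kernels bounded in $L^1$. This is true whether $\tau$ is
frozen or is regarded as the variable dual to $t$.

Set $u=m(D)R_0(z)f$ and $v=(D_1+\sigma)u$, so that
$(D_1-\sigma)v=m(D)f$. Differentiate $\|v(x_1,\cdot)\|^2_{L^2_{x'}}$ in
$x_1$ and use $\im\sigma>0$ to obtain
\begin{equation}\label{eq:flux}
\|v(s,\cdot)\|^2_{L^2_{x'}}\le2\re\la i\,m(D)f,\1_{\{x_1<s\}}v\ra .
\end{equation}
Moving $m(D)$ to the other side and applying \eqref{eq:band}, we get
\[
\|v\|^2_{L^\infty_{x_1}L^2}\les\|f\|_{X^*}
\big(\|v\|_Z+\kappa^{1/2}\|v\|_{L^\infty_{x_1}L^2}\big).
\]
Hence $\kappa^{1/2}\|u\|_{L^\infty_{x_1}L^2}\les\|f\|_{X^*}+\|u\|_Z$. Sum
over $m$, use \eqref{eq:band} again, and add the elliptic part:
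\begin{equation}\label{eq:boot}
\|R_0(z)f\|_X\les\|f\|_{X^*}+\|R_0(z)f\|_Z.
\end{equation}
By \eqref{eq:KT} and \eqref{eq:boot}, both $R_0(z)$ and $R_0(\bar z)$ map
$Z^*$ to $X$. By duality they map $X^*$ to $Z$. A second use of
\eqref{eq:boot} proves \eqref{eq:free1}. The identity
$\eps\|R_0(z)f\|_2^2=\im\la R_0(z)f,f\ra$ gives the first half of
\eqref{eq:free2}, and the second half is its dual.

In \eqref{eq:free3}, the term containing $U$ is controlled by Plancherel's
theorem and \eqref{eq:KT}. The contribution of $R_{\rm ell}$ is controlled
by \eqref{eq:ell} and $Z^*\subset\dot H^{-1}$. For the remaining pieces,
regard $m$ as a space-time multiplier, and let $u=\Gamma^0_\eps mF$ and
$v=(D_1+\sigma)u$. Integrating \eqref{eq:flux} in $\tau$ and using
\eqref{eq:KT},
\[
\|v\|^2_{L^\infty_{x_1}L^2_{t,x'}}\les\|mF\|_{L^2_tZ^*}\|v\|_{L^2_tZ}
\les N\|\beta(D/N)F\|^2_{L^2_tZ^*}.
\]
Since $\kappa\sim N$, the terms containing $w_0$ contribute at most a
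constant times
\[
\iint w_0\big(N|u|^2+N^{-1}|\nabla u|^2\big)\,dx\,dt
\les N\|u\|^2_{L^\infty_{x_1}L^2_{t,x'}}
\les\|\beta(D/N)F\|^2_{L^2_tZ^*}.
\]
The pieces overlap boundedly in $\tau$, so it remains to sum in $N$. The
Littlewood--Paley inequality
$\sum_N\|\beta(D/N)h\|_r^2\les\|h\|_r^2$ holds for $1<r\le2$, and real
interpolation extends it to $Z^*$.
\end{proof}

The next lemma concerns a region separated from the source by a hyperplane.
There an outgoing wave is controlled by its total flux
$\eps\|R_0(z)f\|_2^2$. It matters that the leading constant does not depend
on the separation.

\begin{lemma}\label{lem:oneside}
Let $\nu$ be a unit vector, $0<\eta<1$, and $d\ge\kappa^{-1}$. Suppose $E$
is compact, and that $(x-y)\cdot\nu\ge\eta|x-y|$ and $|x-y|\ge d$ for all
$x\in E'$ and $y\in E$. If $\supp f\subset E$, then for every $J$
\[
[R_0(z)f]_{E'}\le C_n\,\eps^{1/2}\|R_0(z)f\|_2
+C_{n,\eta,J}\,(\kappa d)^{-J}\|f\|_{X^*}.
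\]
\end{lemma}

\begin{proof}
By scaling we may take $\kappa=1$. Let
$\chi_1\in C_c^\infty(\{\frac12<|\xi|<2\})$ equal $1$ near the unit sphere.
Let $\chi=\chi_1\chi_2(\xi\cdot\nu/|\xi|)$, where $\chi_2$ is smooth,
vanishes on $(-\infty,0]$, and equals $1$ on $[\eta/4,\infty)$. Both cutoffs
take values in $[0,1]$. The resolvent identity gives
\begin{gather*}
R_0(z)=2i\eps R_0(\bar z)\chi(D)R_0(z)+K,\\
K=(1-\chi_1)(D)R_0(z)+(\chi_1-\chi)(D)R_0(z)+\chi(D)R_0(\bar z).
\end{gather*}
By \eqref{eq:free2}, the first term applied to $f$ has $X$ norm at most
$C_n\eps^{1/2}\|R_0(z)f\|_2$.

We claim that the kernel of $K$ and all its derivatives decay rapidly on
$\mathcal C=\{x\cdot\nu\ge\eta|x|/2,\ |x|\ge\frac12\}$, uniformly in $z$.
The first summand is a symbol of order $-2$, so the claim holds for it. Up
to constants, the kernels of the other two are
\[
\int_0^\infty\!\!\int e^{itz}e^{i(x\cdot\xi-t|\xi|^2)}(\chi_1-\chi)
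\,d\xi\,dt,\qquad
\int_0^\infty\!\!\int e^{-it\bar z}e^{i(x\cdot\xi+t|\xi|^2)}\chi\,d\xi\,dt .
\]
In the first integral $\xi\cdot\nu\le\eta|\xi|/4$, and in the second
$\xi\cdot\nu\ge0$. For $x\in\mathcal C$ the phase gradients $x\mp2t\xi$
therefore have size at least $c_\eta(|x|+t)$. Integration by parts in $\xi$
proves the claim.

Multiply the kernel by a smooth cutoff that is supported in
$\mathcal C\cap\{|x|\ge d/2\}$ and equals $1$ near
$\{x\cdot\nu\ge\eta|x|,\ |x|\ge d\}$. This does not change $Kf$ near $E'$.
The new kernel has Fourier transform $O(d^{-J}\la\xi\ra^{-2})$, so it maps
$X^*$ to $X$ with norm $O(d^{-J})$.
\end{proof}

We can now identify every obstruction to a uniform bound for $R(z)$.

\begin{lemma}\label{lem:compact}
Assume \eqref{C1} and \eqref{C2}. Let $\im z_k=\eps_k>0$, $u_k\in H^1$ and
$f_k=(H-z_k)u_k$. Suppose that $\|u_k\|_X=1$ and $\|f_k\|_{X^*}\to0$, the
norms being taken with $\kappa_k=|z_k|^{1/2}$. Then, along a subsequence,
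$z_k\to\zeta\in\R$ and $u_k\to u\ne0$ weakly in $\la x\ra L^2$. If
$\zeta=0$, then $u$ is a zero-energy state. Otherwise $u$ is an
eigenfunction of $H$ with eigenvalue $\zeta$, and $\la x\ra u\in L^2$.
\end{lemma}

\begin{proof}
We have $u_k=R_0(z_k)(f_k-Lu_k)$. In view of \eqref{eq:free1},
\begin{equation}\label{eq:nonvanish}
\liminf\|Lu_k\|_{X^*}>0.
\end{equation}
Because $H$ is self-adjoint,
$\eps_k\|u_k\|_2^2\le|\la f_k,u_k\ra|\to0$. Let $E$ and $E'$ be as in
Lemma~\ref{lem:oneside}, and write
\[
R_0(z_k)L_Eu_k=R_0(z_k)(f_k-L_{E^c}u_k)-u_k .
\]
By \eqref{eq:free2},
$\eps_k^{1/2}\|R_0(z_k)L_Eu_k\|_2\le C_n\|L_{E^c}u_k\|_{X^*}+o(1)$. Apply
Lemma~\ref{lem:oneside} to $L_Eu_k$ and \eqref{eq:free1} to
$f_k-L_{E^c}u_k$. The result is
\begin{equation}\label{eq:key}
[u_k]_{E'}\le C_n\|L_{E^c}u_k\|_{X^*}+C_{\eta,J}(\kappa_kd)^{-J}+o(1).
\end{equation}

\emph{Step 1: the sequence $z_k$ is bounded.} Suppose that
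$\kappa_k\to\infty$ along a subsequence. By \eqref{eq:e} the measures
$e(u_k)\,dx$ have bounded mass, so we may assume that they converge vaguely
to a finite measure $\mu$. We claim that some $\delta_n>0$ has the
following property.

\smallskip
\emph{Let $\Pi=\{x\cdot\nu>t\}$ with $\mu(\partial\Pi)=0$. If
$\overline\Pi\cap\supp\mu$ lies in an open set $O$ with
$\gamma(O)\le\delta_n$, then $\mu(\Pi)=0$.}
\smallskip

Let $\ell=\limsup\|L_\Pi u_k\|_{X^*}$, which is finite by \eqref{eq:LE}.
For $0<d<R$, apply \eqref{eq:key} with
\[
E=\overline{B_R}\setminus\Pi,\qquad E'=B_R\cap\{x\cdot\nu>t+d\},\qquad
\eta=d/2R .
\]
Since $E^c=\Pi\cup\{|x|>R\}$, this gives
\begin{equation}\label{eq:cap}
\limsup\,[u_k]_{E'}\le C_n(\ell+\rho(R)).
\end{equation}
Now divide $\Pi$ into four parts: $E'\cap O$, $E'\setminus O$, the slab
$(\Pi\cap B_R)\setminus E'$, and $\Pi\setminus B_R$. Use \eqref{eq:LE} on
the first and last parts, and \eqref{eq:e} on the other two. The compact
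set $\overline{E'}\setminus O$ misses $\supp\mu$, so the second part
contributes nothing in the limit. Therefore
\[
\ell\le C_n\delta_n(\ell+\rho(R))
+C\mu(\{t\le x\cdot\nu\le t+d\})^{1/2}+C_n\rho(R).
\]
Let $d\to0$ and $R\to\infty$. If $C_n\delta_n<1$, we conclude that
$\ell=0$. Then \eqref{eq:cap} and \eqref{eq:e} give
$\mu(E')\les\rho(R)^2$, and the same limits give $\mu(\Pi)=0$. This proves
the claim.

For a given $\nu$, the condition $\mu(\partial\Pi)=0$ excludes only
countably many $t$. Take $O=\{|x|>R\}$ with $R$ large, $\nu=\pm e_j$ and
$t>R$. The claim shows that $\supp\mu$ is compact. If $\mu\ne0$, let $x_0$
be a point of $\supp\mu$ farthest from the origin, and write
$x_0=|x_0|\nu$. For $t$ slightly below $|x_0|$, the set
$\overline\Pi\cap\supp\mu$ lies in an arbitrarily small ball about $x_0$.
So $\mu(\Pi)=0$, which is impossible because $x_0\in\Pi$. Hence $\mu=0$.
By \eqref{eq:e} and \eqref{eq:LE},
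$\limsup\|Lu_k\|_{X^*}\les\rho(R)$ for every $R$, contradicting
\eqref{eq:nonvanish}.

\emph{Step 2: the limit is not zero.} By Step 1 and \eqref{eq:loc}, we may
assume that $z_k\to\zeta$ and that $u_k\to u$ weakly in $H^1_{\rm loc}$,
$Z$ and $\la x\ra L^2$. Then $(H-\zeta)u=0$ in the sense of distributions.
Suppose $u=0$. If $L'$ has bounded, compactly supported coefficients, then
Rellich's compactness theorem and \eqref{eq:loc} give
$\|L'u_k\|_{X^*}\to0$. By \eqref{C1}, \eqref{C2} and \eqref{eq:LE} applied
to $L-L'$, we can make $\|(L-L')u_k\|_{X^*}$ uniformly small. This again
contradicts \eqref{eq:nonvanish}.

\emph{Step 3: decay.} If $\zeta=0$, then \eqref{eq:loc} bounds
$\|\nabla u\|_{L^2(B_R)}$ independently of $R$. So $u\in\dot H^1$, and $u$
is a zero-energy state.

If $\zeta\ne0$, let $T(R)=\limsup[u_k]_{\{|x|>R\}}$ and
$\Lambda=2\sqrt n$. Apply \eqref{eq:key} with $E=\overline{B_R}$, $d=R$ and
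$\eta=1/(4\sqrt n)$, taking for $E'$ each of the $2n$ sets
$\{|x|>\Lambda R,\ \pm x_j\ge|x|/\sqrt n\}$. Together with \eqref{eq:LE}
this gives, for large $R$,
\[
T(\Lambda R)\le C\rho(R)T(R)+C_JR^{-J}.
\]
Eventually $C\rho(R)\le\frac12\Lambda^{-J}$, so iteration shows that
$T(R)=O(R^{-J})$ for every $J$. By \eqref{eq:loc}, $u\in H^1$ and
$\la x\ra u\in L^2$. Thus $u$ is an eigenfunction, and $\zeta$ is real.
\end{proof}

Let $\E$ be the linear span of the eigenfunctions of $H$ that satisfy
$\la x\ra\psi\in L^2$. Let $P$ be the orthogonal projection onto
$\E^\perp$.

\begin{lemma}\label{lem:res}
If {\rm(i)} holds, then $\E$ is finite dimensional, $P=P_{ac}$, and
\begin{equation}\label{eq:res}
\|R(z)Pf\|_X\les\|f\|_{X^*},\qquad\|(I-P)v\|_X\les\|v\|_e .
\end{equation}
\end{lemma}

\begin{proof}
Under (i), the limit $u$ in Lemma~\ref{lem:compact} always belongs to $\E$.
Apply the Gram--Schmidt process in each eigenspace to obtain an orthonormal
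system of eigenfunctions $\psi_k\in\E$, with eigenvalues $E_k$, whose
closed span contains $\E$. Suppose that the system is infinite. Put
$z_k=E_k+i\eps_k$ and $u_k=\psi_k/\|\psi_k\|_X$. Then
\[
\|(H-z_k)u_k\|_{X^*}\les\eps_k\|\psi_k\|_{Z^*}/\|\psi_k\|_Z,
\]
which tends to zero for a suitable choice of $\eps_k$. The limit $u\in\E$
is orthogonal to every $\psi_j$, because $u_k\perp\psi_j$ for $k>j$. This
contradicts $u\neq0$, so $\dim\E<\infty$.

In the same way, no sequence in Lemma~\ref{lem:compact} can be orthogonal
to $\E$. Hence $\|u\|_X\les\|(H-z)u\|_{X^*}$ for all
$u\in H^1\cap\E^\perp$.

Since $\kappa w_0+U\ge(1+\kappa)\la x\ra^{-2}$, we have
$|\la v,\psi_k\ra|\les(1+\kappa)^{-1/2}\|v\|_e$. By \eqref{eq:ell},
$\|\psi_k\|_X\les(1+\kappa)^{1/2}$. This proves the second bound in
\eqref{eq:res}. It follows that $P$ is uniformly bounded on $X$ and on
$X^*$, and the first bound follows.

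Finally, $\la R(z)Pf,Pf\ra$ is bounded in $z$ for each $f\in C_c^\infty$.
So the spectral measure of $Pf$ has a bounded density, and $P=P_{ac}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof that {\rm(i)} implies {\rm(ii)} and \eqref{eq:kato}]
Let $f=Pf$ and $g$ belong to $L^2$, and put $u=R(z)f$ and $u_0=R_0(z)f$.
The resolvent identity gives $u=Pu_0-R(z)PLu_0$. By \eqref{eq:e} and
\eqref{eq:res}, $\|u\|_e\les\|u_0\|_e$. The other form of the identity,
$u=u_0-R_0(z)Lu$, then yields
\[
\big|\la(R(z)-R_0(z))f,g\ra\big|=|\la Lu,R_0(\bar z)g\ra|
\les\|R_0(z)f\|_e\,\|R_0(\bar z)g\|_e .
\]
Take $f=P\hat F(\tau)$ and $g=\hat G(\tau)$, where $F$ and $G$ are
test functions, and integrate in $\tau$. The projection $P$ is bounded on
$Z^*$, since $\E\subset Z\cap Z^*$. By \eqref{eq:KT} and \eqref{eq:free3},
\[
|\la\Gamma_\eps PF,G\ra|\les\|F\|_{L^2_tZ^*}\|G\|_{L^2_tZ^*}.
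\]
Letting $\eps\to0$ proves \eqref{eq:inhom} at the double endpoint, in its
Lorentz form. The identity
\[
\Big\|\int e^{isH}PF(s)\,ds\Big\|_2^2
=2\re\iint_{s<t}\la e^{-i(t-s)H}PF(s),F(t)\ra\,ds\,dt
\]
and duality give \eqref{eq:hom} at the endpoint. Interpolation with
conservation of the $L^2$ norm gives the other pairs. Composing
\eqref{eq:hom} with its dual proves \eqref{eq:inhom} without the
restriction $s<t$. The Christ--Kiselev lemma \cite{CK01} allows that
restriction to be inserted whenever $\tilde p'<p$, which covers all
remaining cases.

For \eqref{eq:kato} we use Kato's argument \cite{K65}. By \eqref{eq:res},
\[
\eps\|R(z)Pf\|_2^2=\im\la R(z)Pf,f\ra\les\|f\|^2_{X^*},
\]
and by duality $\eps^{1/2}\|R(\bar z)Ph\|_X\les\|h\|_2$. For $u_0\in H^1$,
the Fourier transform of $e^{-\eps|t|}e^{-itH}Pu_0$ is
$2\eps R(\bar z)PR(z)u_0$, and
\[
\int_\R\|2\eps R(\bar z)PR(z)u_0\|_X^2\,d\tau
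\les\int_\R\eps\|R(z)u_0\|_2^2\,d\tau=\pi\|u_0\|_2^2.
\]
Since $\|g|\nabla|^{1/2}v\|_2\le\|g^2\|_\M^{1/2}\|v\|_X$, Plancherel's
theorem and the limit $\eps\to0$ prove \eqref{eq:kato}.
\end{proof}

\begin{proof}[Proof of the local estimates]
The limit $\zeta$ in Lemma~\ref{lem:compact} is real. Therefore
$\|R(z)f\|_X\les\|f\|_{X^*}$ on the line $\im z=1$, with no spectral
assumption. The preceding argument with $P=I$ and $\eps=1$ shows that
$\Gamma_1$ maps $L^2_tZ^*$ to $L^2_tZ$. On a bounded interval the damping
factor $e^{-t}e^{s}$ can be removed. The other estimates follow as before.
\end{proof}

The remaining assertions rest on a weighted inequality. Let $\psi$ be a
zero-energy state, and set
\[
\phi_R=\min(|x|,R)^2,\qquad I_R=\int_{B_R}|x|^2|\psi|^2 .
\]
From $\re Q(\psi,\phi_R^2\psi)=0$ we get
$Q(\phi_R\psi,\phi_R\psi)=\int|\nabla\phi_R|^2|\psi|^2=4I_R$. By
\eqref{eq:garding},
\begin{equation}\label{eq:ims}
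(1-\delta)\|\nabla(\phi_R\psi)\|_2^2\le4I_R+C_{\delta,\psi}
\quad\text{for all }R.
\end{equation}

\begin{proof}[Proof of {\rm(i)} when $n\ge7$ or $V\ge0$]
Hardy's inequality gives
$\frac{(n-2)^2}4I_R\le\|\nabla(\phi_R\psi)\|_2^2$. For $n\ge7$ the constant
exceeds $4$, so \eqref{eq:ims} with small $\delta$ bounds $I_R$ uniformly.
If $V\ge0$, then $Q(\psi,\psi)=0$ and the diamagnetic inequality force
$\nabla|\psi|=0$, so $\psi=0$.
\end{proof}

\begin{proof}[Proof that {\rm(ii)} implies {\rm(i)}]
As explained before \eqref{eq:KT}, the double endpoint estimate gives
$\|R(i\eps)P_{ac}f\|_{q_*}\les\|f\|_{q_*'}$. Let $P_0$ be the projection
onto $\ker H$, let $f\in C_c^\infty$, and put
$v_\eps=R(i\eps)(I-P_0)f$. The range of $I-P_0-P_{ac}$ is spanned by
finitely many eigenfunctions with nonzero eigenvalues. So $v_\eps$ is
bounded in $L^{q_*}$. Because $P_0v_\eps=0$, we have
$Q(v_\eps,v_\eps)=\re\la f,v_\eps\ra$, and \eqref{eq:garding} shows that
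$v_\eps$ is bounded in $\dot H^1$. A weak limit $v\in\dot H^1$ satisfies
\begin{equation}\label{eq:solve}
Q(v,\cdot)=\la f-P_0f,\cdot\,\ra .
\end{equation}
Thus $P_0f\in\dot H^{-1}$ for every $f\in C_c^\infty$. Since $\ker H$ is
finite dimensional, $\ker H\subset\dot H^{-1}$.

Now test \eqref{eq:solve} against a zero-energy state $\psi$. The left side
vanishes. If $\psi_j$ is an orthonormal basis of $\ker H$, this says that
$\la f,\psi\ra=\sum_j\la f,\psi_j\ra\la\psi_j,\psi\ra$ for all $f$. Hence
$\psi\in\ker H\subset L^2\cap\dot H^{-1}$. By \eqref{eq:ims},
\[
I_R\le\la\psi,\phi_R\psi\ra
\le\|\psi\|_{\dot H^{-1}}\|\nabla(\phi_R\psi)\|_2\les I_R^{1/2}+1,
\]
so $|x|\psi\in L^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:counter}}\label{sec:counter}

Both parts use approximate solutions, as in the counterexamples of
\cite{Du07,GVV06,FG11}. Suppose \eqref{eq:local} holds, and let $T\le1$.
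Let $v$ be smooth, with compact spatial support in a region where $A$ is
smooth. Duhamel's formula and Minkowski's inequality give
\begin{equation}\label{eq:test}
\|v\|_{L^p([0,T];L^q)}\le C\Big(\|v(0)\|_2
+\int_0^T\|(i\partial_t-H)v\|_2\,dt\Big).
\end{equation}
Here $H=-\Delta+2iA\cdot\nabla+i\dv A+|A|^2$. We write $x=(x_1,x')$.

\begin{proof}[Proof of {\rm(a)}]
We build a waveguide. Let $\varphi>0$ be smooth and radial on $\R^{n-1}$,
and equal outside the unit ball to an exponentially decaying solution of
$\Delta\varphi=\varphi$. Then $\alpha=1-\Delta\varphi/\varphi$ has compact
support, and $(-\Delta-\alpha)\varphi=-\varphi$.

Fix $M,r,\varrho>0$, and let $\lambda$ be large. Put
$\delta=(2\lambda M)^{-1/2}$ and $T=r/4\lambda$. Choose cutoffs
$\chi_1\in C_c^\infty(r,2r)$, equal to $1$ on $[\frac98r,\frac{15}8r]$, and
$\chi_2\in C_c^\infty(|x'|<\varrho)$, equal to $1$ near zero. Fix a nonzero
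$g\in C_c^\infty(-1,1)$, and set
\begin{align*}
A&=M\chi_1(x_1)\,\alpha(x'/\delta)\,e_1,\\
v&=e^{i\lambda x_1-i(\lambda^2-\delta^{-2})t}\,
g\Big(\frac{x_1-\frac54r-2\lambda t}{\sqrt T}\Big)\varphi(x'/\delta)\chi_2(x').
\end{align*}
For $0\le t\le T$ we have $\chi_1=1$ on $\supp v$, and there
$2\lambda A_1=\delta^{-2}\alpha(x'/\delta)$. The terms that survive in
$(i\partial_t-H)v$ come from $\partial_1^2$ and $A_1\partial_1$ acting on
$g$, from $|A|^2$, and from derivatives of $\chi_2$. Relative to
$\|v(0)\|_2$, their $L^2$ norms are $O(T^{-1})$, $O(MT^{-1/2})$, $O(M^2)$
and $O(\lambda^{-\infty})$. So for large $\lambda$ the bracket in
\eqref{eq:test} is $O(\|v(0)\|_2)$, with a constant depending only on $n$.
On the other hand, with $\sigma=\frac12-\frac1q>0$,
\[
\frac{\|v\|_{L^p([0,T];L^q)}}{\|v(0)\|_2}\sim
T^{n\sigma/2}\big(T^{1/2}\delta^{n-1}\big)^{-\sigma}
\sim(Mr)^{(n-1)\sigma/2}.
\]

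Now choose a lacunary sequence $r_k$ tending to $0$ or to $\infty$, as
appropriate. Take $\varrho_k=r_k$ and
$M_k=c\,r_k^{-1}\inf_{[r_k,3r_k]}\theta$, with $c$ small. The corresponding
potentials $A_k$ live in disjoint tubes and satisfy
$|A_k|\le\theta(|x|)/|x|$, while $M_kr_k\to\infty$. The width of
$\supp A_k$ tends to zero as $\lambda_k\to\infty$. We can therefore make
$A_k$ smaller than $2^{-k}$ in $L^1\cap L^k$ and in $L^1_{x_j}L^\infty$ for
$j\ge2$. For $A=\sum A_k$, no constant $C$ is possible in \eqref{eq:test}.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
We build a cavity. A spherical wave passes through a focus. At each of many
dyadic scales, an oscillating potential diverts part of the outgoing wave
into a plane wave, and a second one feeds that back into the incoming wave.
This is a two-step version of the Wigner--von Neumann mechanism.

The construction is inductive. Suppose that the potential built so far is
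smooth, and that it and all earlier test functions are supported in
$B_\varrho$, with $\varrho\ge1$. Move the origin to the point
$4\varrho e_2$. The old potential is then supported where
$|x_1|\le|x|/3$ and $|x'|\le5\varrho$. Let $r_k=2^{k+4}\varrho$ and
$\theta_k=c\,\theta(3r_k)$, where $c$ is a small dimensional constant. By
choosing $K$ large we can make $S=\sum_{k=1}^K\theta_k^2$ as large as we
please. It suffices to add a smooth, compactly supported potential outside
the old ball that forces $C\gtrsim S^{1/2}$ in \eqref{eq:test}.

\emph{The amplitudes.} Write $\omega=x/|x|$ and
$\phi=\operatorname{sign}(x_1)|x|$. Let
$b_*(x)=\beta_1(|x_1|)\beta_2(|x'|)$, where $\beta_1$ is smooth and
nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and
$\beta_2\in C_c^\infty(\frac12,1)$ is nonnegative and nonzero. On
$\supp\partial_1b_*$ we have $0.7\le|\omega_1|\le0.98$. Let $h_0$ be smooth
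with values in $[0,1]$, vanishing on $[0,\frac12]$ and equal to $1$ on
$[\frac23,1]$. Define $b$ and $a\ge0$ by
\begin{align*}
b(x)&=\sum_{k=1}^K\theta_kr_k^{-(n-1)/2}b_*(x/r_k),\\
|x|^{n-1}a(x)^2&=h_0(|\omega_1|)^2
+\int_{|x|}^\infty|\partial_1(b^2)(s\omega)|\,s^{n-1}\,ds.
\end{align*}
The summands of $b$ have disjoint supports. The integral vanishes unless
$h_0=1$, so $a$ is smooth away from the origin. Since
$x_1\partial_1b\le0$,
\begin{equation}\label{eq:transport}
\dv(a^2\nabla\phi)=\partial_1(b^2).
\end{equation}
For $|x|\ge3r_K$ we have $a\le|x|^{-(n-1)/2}$. Near the origin $a$ agrees
with
\[
a_0=|x|^{-(n-1)/2}h(|\omega_1|),\qquad h^2=h_0^2+S\,h_*,
\]
where $h_*(|\omega_1|)=\int_0^\infty|\partial_1(b_*^2)(s\omega)|s^{n-1}ds$
is a fixed nonzero function. Finally put $\Theta=-2\partial_1b/a$ on
$\supp\partial_1b$, and $\Theta=0$ elsewhere. On that support
$a\ge|x|^{-(n-1)/2}$, so $\Theta$ is smooth and
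$|\Theta|\les\theta_k/r_k$ on the $k$th piece.

\emph{The potential and the quasimode.} Consider the solution of
$(\Delta+\lambda^2)u_0=0$ given by
\[
u_0(x)=e^{i(n-1)\pi/4}\Big(\frac{\lambda}{2\pi}\Big)^{\frac{n-1}2}
\int_{S^{n-1}\cap\{\xi_1>0\}}e^{i\lambda x\cdot\xi}h(\xi_1)\,d\xi .
\]
Below, $O(\cdot)$ refers to $\lambda\to\infty$ with all other parameters
fixed. By stationary phase, $|u_0|=O(|x|^{-(n-1)/2})$. On compact sets not
containing the origin,
\[
u_0=a_0e^{i\Phi}+O(\lambda^{-1}),\qquad
\nabla u_0=i\lambda a_0e^{i\Phi}\nabla\phi+O(1),
\]
where $\Phi=\lambda\phi+\frac{(n-1)\pi}2\1_{\{x_1<0\}}$. Let
$\Psi=-\lambda x_1$, and define the new part of the potential by
\[
A=\Theta\,\frac{\nabla\phi-e_1}{1-|\omega_1|}\,\sin(\Psi-\Phi).
\]
On its $k$th piece, the distance to the original origin is between
$\varrho$ and $3r_k$. So it obeys the required pointwise bound if $c$ is
small. Because $\partial_1\phi=|\omega_1|$,
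\[
A\cdot\nabla\Phi=A\cdot\nabla\Psi=\lambda\Theta\sin(\Psi-\Phi),
\]
and consequently $\dv A=O(1)$.

Put $u_1=u_0+(a-a_0)e^{i\Phi}+be^{i\Psi}$. By \eqref{eq:transport} and
direct calculation, locally uniformly,
\begin{align*}
(-\Delta-\lambda^2)u_1&=-i\lambda\Theta\big(ae^{i\Psi}-be^{i\Phi}\big)+O(1),\\
2iA\cdot\nabla u_1&=i\lambda\Theta\big(ae^{i\Psi}-be^{i\Phi}+y\big)+O(1),
\end{align*}
where $y=be^{i(2\Psi-\Phi)}-ae^{i(2\Phi-\Psi)}$. The old potential
contributes only $O(1)$, since $a$, $a_0$ and $b$ vanish near its support.
The two phases in $y$ are nonresonant: each has squared gradient
$\lambda^2+4\lambda^2(1+|\omega_1|)$. Hence
\[
u_2=u_1-\frac{i\,\Theta\,y}{4\lambda(1+|\omega_1|)}
\]
satisfies $(H-\lambda^2)u_2=O(1)$ locally uniformly.

Let $u=\chi(x/R)u_2$, where $\chi\in C_c^\infty(B_2)$ equals $1$ on $B_1$.
Choose $R$ large depending on $K$ and $\varrho$, and then choose $\lambda$
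large. The bound on $a$ for $|x|\ge3r_K$ gives
\[
\|u\|_2\les R^{1/2},\qquad\|(H-\lambda^2)u\|_2\les\lambda R^{-1/2},
\]
with constants depending only on $n$. On the ball $|x|\le\lambda^{-1}$ we
have $u=u_0$ and $|u_0|\gtrsim S^{1/2}\lambda^{(n-1)/2}$. So
$\|u\|_{q_*}\gtrsim(S\lambda)^{1/2}$.

Apply \eqref{eq:test} to $v=e^{-i\lambda^2t}u$ with $T=R/\lambda\le1$. The
left side is at least a constant times $(SR)^{1/2}$, and the bracket is
$O(R^{1/2})$. Thus $C\gtrsim S^{1/2}$. Later stages do not meet the support
of $u$, so this lower bound persists. Letting $S\to\infty$ along the
induction completes the proof.
\end{proof}

\end{document}
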